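# All scales of radial bubbling for the 3D energy-critical wave equation, and bubble towers in dimensions 4 and 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shen proved that a radial solution of the three-dimensional focusing energy-critical wave equation has at most one bubble. We sharpen this to an exact classification. The scales $\lambda(t)$ that occur, in finite or infinite time, are up to asymptotic equivalence precisely those with $\int\lambda'^2/\lambda\,dt<\infty$ (and $\lambda\to0$ in finite time). The solutions themselves are parametrized, inside the light cone, by their values on the axis. We also show that the one-bubble theorem is special to dimension three. In dimensions four and five there are radial type II blow-up solutions with any number of bubbles, which disproves a conjecture of Shen.

## 1. Introduction

We consider real radial solutions of
$$\Box u:=u_{tt}-\Delta u=f(u):=|u|^{p-1}u,\qquad p=\tfrac{d+2}{d-2},\qquad d\in\{3,4,5\}.\tag{1.1}$$
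Let $\mathcal H$ be the space of radial pairs in $\dot H^1\times L^2(\mathbb R^d)$. A solution on an interval $I$ satisfies $\vec u=(u,u_t)\in C(I;\mathcal H)$, $u\in L^p_{\rm loc}(I;L^{2p})$, and Duhamel's formula. With $D=(d-2)/2$, the ground states are
$$W(r)=\Big(1+\frac{r^2}{d(d-2)}\Big)^{-D},\qquad W_\lambda(r)=\lambda^{-D}W(r/\lambda).$$
We write $T$ for the maximal forward time. Put $L(t)=T-t$ if $T<\infty$, and $L(t)=t$ if $T=\infty$.

### Previous results

Apart from the local Cauchy theory, the only result on (1.1) that we use is the following.

**Theorem (Duyckaerts–Kenig–Merle [4]).** *Let $d=3$ and let $u$ be a radial solution. Either $T<\infty$ and $\|\vec u(t)\|_{\mathcal H}\to\infty$, or there are a finite-energy free wave $u_L$, an integer $J\ge0$, signs $\iota_j$ and scales $\lambda_j(t)>0$ such that, as $t\to T$,*
$$\vec u(t)=\vec u_L(t)+\sum_{j=1}^J\iota_j(W_{\lambda_j(t)},0)+o_{\mathcal H}(1),\qquad \lambda_1\ll\dots\ll\lambda_J\ll L.\tag{1.2}$$
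*If $J=0$, then $T=\infty$.*

We call $u$ *bubbling* if (1.2) holds with $J\ge1$. The best previous classification is due to Shen [17]: in dimension three, every bubbling solution has $J=1$. It places no restriction on the scale beyond $\lambda\ll L$. The following scales had been constructed.

- For $T<\infty$: $(T-t)^{1+\nu}$ for $\nu>0$ (Krieger–Schlag–Tataru [15], Krieger–Schlag [14]), and certain small oscillating perturbations of these for $\nu>3$ (Donninger–Huang–Krieger–Schlag [2]).
- For $T=\infty$: $t^\alpha$ for small $|\alpha|$ (Donninger–Krieger [3]), and scales with $|\lambda^{(k)}|\le C_kt^{-k}\lambda$, where $C_1,C_2$ are small (Pillai [16]).

Shen also conjectured that in each dimension the number of bubbles of a radial solution is at most some $N(d)<\infty$. Radial two-bubbles exist for $d=6$ [8]. Towers of any length exist for wave maps of equivariance degree at least two [6, 13], which correspond to $d\ge6$. For $d\le5$, the multi-bubbles known to us are non-radial [1, 5, 10]. For the critical heat equation with $d=3,4,5$, bounded radial solutions have at most one bubble [11].

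### New results

Call a positive, locally absolutely continuous function $\lambda$ on some $[t_0,T)$ *admissible* if
$$\int_{t_0}^T\frac{\lambda'(t)^2}{\lambda(t)}\,dt<\infty,\qquad\text{and }\lambda(t)\to0\text{ as }t\to T\text{ in case }T<\infty.$$
By Cauchy–Schwarz, this implies $\lambda\ll L$. We show in Section 2 that every radial solution in dimension three has a trace $u(\cdot,0)\in L^2_{\rm loc}$.

**Theorem A.** *Let $d=3$.*

*(a) Every bubbling solution has exactly one bubble, with an admissible scale. That is, there are a sign $\iota$, a free wave $u_L$ and an admissible $\lambda$ such that*
$$\vec u(t)=\vec u_L(t)+\iota(W_{\lambda(t)},0)+o_{\mathcal H}(1).\tag{1.3}$$
*Moreover $u-\iota W_\lambda\in L^2([t_0,T);L^\infty(\mathbb R^3))$ for some $t_0<T$. In particular, $u(\cdot,0)-\iota\lambda^{-1/2}\in L^2(t_0,T)$.*

*(b) Conversely, let $T\le\infty$, let $\iota=\pm1$, let $\lambda$ be admissible and let $g\in L^2(t_0,T)$. There is a bubbling solution with maximal time $T$ that satisfies (1.3) and*
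$$u(t,0)=\iota\lambda(t)^{-1/2}+g(t)\quad\text{for a.e. $t$ near $T$}.$$

*(c) Two radial solutions on $[t_1,T)$ with the same trace coincide in $\{r<\min(t-t_1,T-t)\}$.*

Identify two solutions if they agree in a region as in (c). Then $u\mapsto u(\cdot,0)$ is a bijection from the bubbling solutions with maximal time $T$ onto the germs at $T$ of the functions $\pm\lambda^{-1/2}+g$, with $\lambda$ admissible and $g\in L^2$.

In (1.3), $u_L$ is determined by a weak limit, so $\lambda$ is determined up to a factor $1+o(1)$. Hence **a scale occurs if and only if it is asymptotic to an admissible one**. Hardy's inequality for $\sqrt\lambda$ gives the new necessary condition
$$\int^T\lambda(t)L(t)^{-2}\,dt<\infty.$$
For example:

- $\lambda=L\,|\log L|^{-\beta}$ occurs if and only if $\beta>1$, in finite and in infinite time.
- $\lambda=t^\alpha$ occurs for every $\alpha<1$.
- $\lambda=e^{-t}$ and $\lambda=e^{-1/(T-t)}$ occur.

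**Theorem B.** *Let $d\in\{4,5\}$. For every $J\ge1$ there is a radial solution with $T<\infty$ that satisfies (1.2) with exactly $J$ bubbles, all positive.*

Thus Shen's conjecture fails in dimensions four and five. Our solutions are in the energy class, and we do not claim higher regularity. We do not treat infinite-time towers.

### Method

We use $r$ as the evolution variable, a device familiar from the control of one-dimensional waves. In this direction the potential of a bubble is integrable, so no spectral theory is needed.

The maximal-function proof of the radial $L^2L^\infty$ estimate is due to Klainerman and Machedon [12]. From [17] we take the use of radiation profiles and the idea of fixing $\lambda$ by a condition at a large multiple of $\lambda$. We do not use the theorem of [17]; it is reproved in Section 5.

For Theorem B we insert one bubble at a time, as in [9, 13], using matched correctors in the spirit of [7, 15, 16]. The new point is that the inserted scale oscillates rapidly. As for Kapitza's pendulum, this produces a mean force, which balances the force of the outer bubbles.

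Throughout, $\chi$ is a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

## 2. Linear tools in dimension three

In Sections 2–5, $d=3$, and $M$ is the centred Hardy–Littlewood maximal operator on $\mathbb R$. On a time interval $I$ put
$$\|h\|_S=\|h\|_{L^2L^\infty}+\|h\|_{L^\infty L^6}.$$
Hölder's inequality gives
$$\|h^4\tilde h\|_{L^1L^2}\le\|h\|_{L^\infty L^6}^3\|h\|_{L^2L^\infty}\|\tilde h\|_{L^2L^\infty}.\tag{2.1}$$

**Profiles.** Extend radial functions evenly to $x\in\mathbb R$. The *profile* of a time-dependent pair $(h_0,h_1)\in\mathcal H$ is
$$G(t,s)=\big[\partial_x(xh_0)+xh_1\big](t,s-t).$$
For each $t$ this defines an isomorphism $\mathcal H\to L^2(\mathbb R)$, with $\|(h_0,h_1)\|_{\mathcal H}^2=2\pi\|G(t)\|_2^2$. Its inverse is given by
$$rh_0(t,r)=\frac12\int_{t-r}^{t+r}G(t,s)\,ds,\qquad rh_1(t,r)=\frac{G(t,t+r)-G(t,t-r)}2.\tag{2.2}$$
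If $G^*(s)=\sup_t|G(t,s)|$, then $\|h_0(t)\|_\infty\le MG^*(t)$. With Sobolev's inequality this gives
$$\|h_0\|_S\le C\|G^*\|_2.\tag{2.3}$$

Let $U$ be the profile of $\vec u$. Since $(\partial_t-\partial_x)(\partial_t+\partial_x)(xu)=x\Box u$, Duhamel's formula for $\Box u=F\in L^1_{\rm loc}L^2$ is equivalent to
$$\partial_tU(t,s)=(xF)(t,s-t).\tag{2.4}$$
We always take the representative that is locally absolutely continuous in $t$ for a.e. $s$. Free waves are those whose profile is independent of $t$.

For $\Phi$ on $I\times\mathbb R$, extended by zero, define
$$\|\Phi\|_{\mathcal N}=\Big\|\int|\Phi(t,s-t)|\,dt\Big\|_{L^2_s},\qquad \mathcal K\Phi(t,r)=\frac1{2r}\int_{t-r}^{t+r}\!\int_s^t\Phi(\tau,s-\tau)\,d\tau\,ds.$$
Minkowski's inequality and (2.3) give
$$\|xF\|_{\mathcal N}\le\|F\|_{L^1L^2},\qquad\|\mathcal K\Phi\|_S\le C\|\Phi\|_{\mathcal N}.\tag{2.5}$$
We also have the causality property
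$$\mathcal K\Phi(t,r)\text{ depends only on the values }\Phi(\tau,x)\text{ with }|x|+|\tau-t|\le r.\tag{2.6}$$
By (2.3)–(2.5), solutions belong to $S$ on compact intervals.

**The trace.** For a solution, set $u(s,0):=U(s,s)$. This function is in $L^2_{\rm loc}$. If $[t-r,t+r]\subset I$, then (2.2) and (2.4) give
$$u(t,r)=\frac1{2r}\int_{t-r}^{t+r}u(s,0)\,ds+\mathcal K[xu^5](t,r).\tag{2.7}$$
By (2.5) and (2.6), $u(\cdot,r)\to u(\cdot,0)$ in $L^2_{\rm loc}$ as $r\to0$.

**The equation near a bubble.** Put $q(y)=yW(y)$ and $\psi=q-2yq'$. Then
$$\psi''+5W^4\psi=0,\qquad\psi(0)=0,\qquad\psi(\infty)=\sqrt3,\qquad|\psi'(y)|\le C(1+|y|)^{-3}.$$
We always write $\lambda=a^2$ with $a>0$. Thus $xW_\lambda=a\,q(x/a^2)$ and $\partial_a(xW_\lambda)=\psi(x/\lambda)$.

Let $\lambda(t)$ be locally Lipschitz, let $h=u-W_\lambda$, and let $G$ be the profile of $\vec u-(W_\lambda,0)$. By (2.4), the equation $\Box u=u^5+F$ is equivalent to
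$$\partial_tG(t,s)=(\Phi[h]+xF)(t,s-t),\qquad\Phi[h]=x\big((W_\lambda+h)^5-W_\lambda^5\big)-\frac{a'}\lambda\,\psi'\Big(\frac x\lambda\Big).\tag{2.8}$$

**Lemma 1.** *For $k\ge0$ put $|k|_*=\big(\int_0^\infty k^3(1+y)^4dy\big)^{1/3}$. For every measurable $\lambda(t)>0$ and every $m\in L^2$,*
$$\big\|m(t)\lambda(t)^{-1}k(|x|/\lambda(t))\big\|_{\mathcal N}\le C|k|_*\|m\|_2,$$
*where $C$ is an absolute constant.*

*Proof.* Pairing with $0\le\phi\in L^2_s$ gives $\int|m(t)|\int k(|y|)\phi(t+\lambda(t)y)\,dy\,dt$. By Hölder's inequality, the inner integral is at most
$$C|k|_*\Big(\int\frac{\phi^{3/2}(t+\lambda(t)y)}{(1+|y|)^2}\,dy\Big)^{2/3}\le C|k|_*\big(M\phi^{3/2}(t)\big)^{2/3}.$$
Now use Cauchy–Schwarz and the boundedness of $M$ on $L^{4/3}$. ∎

## 3. Proof of Theorem A(b) and A(c)

By symmetry, take $\iota=1$.

**Step 1: regularizing the scale.** Admissibility gives $a'\in L^2$. Increase $t_0$ so that $\|a'\|_{L^2(t_0,T)}\le\frac12$, and set $t_{k+1}=t_k+a(t_k)^2$. If $T<\infty$, then $a(t)^2\le(T-t)/4$, so $t_k<T$ for all $k$. Since $a$ is positive and continuous, $t_k\to T$.

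Let $\tilde a$ be the piecewise linear interpolant of $a$ at the points $t_k$, and put $\epsilon_k=\|a'\|_{L^2(t_k,t_{k+1})}$. On $[t_k,t_{k+1}]$, both $a$ and $\tilde a$ differ from $a(t_k)$ by at most $\epsilon_ka(t_k)$, and $|\tilde a'|\le\epsilon_k/a(t_k)$. Since $\sum\epsilon_k^2<\infty$, it follows that
$$\tilde a/a\to1,\qquad(\tilde a^2)'\to0,\qquad\tilde a'\in L^2,\qquad a^{-1}-\tilde a^{-1}\in L^2.$$
We may therefore replace $(a,g)$ by $(\tilde a,\,g+a^{-1}-\tilde a^{-1})$. After increasing $t_0$, we may assume that on $I=[t_0,T)$
$$\|\lambda'\|_\infty+\|a'\|_2+\|g\|_2\le\epsilon,$$
with $\epsilon$ as small as we wish. Extend $g$ by zero.

**Step 2: a fixed point.** We solve
$$h=\mathcal Th:=\frac1{2r}\int_{t-r}^{t+r}g(s)\,ds+\mathcal K\Phi[h]\qquad\text{on }I\times\mathbb R^3.$$
By (2.3), (2.5) and Lemma 1, $\|\mathcal T0\|_S\le C\epsilon$. Also
$$|\Phi[h]-\Phi[\tilde h]|\le C\big(\lambda^{-1}k(|x|/\lambda)+|x|(h^4+\tilde h^4)\big)|h-\tilde h|,\qquad k(y)=yW(y)^4.$$
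Since $|k|_*<\infty$, for any $\eta>0$ there is a finite partition $0=y_0<\dots<y_n=\infty$ with $|k\mathbf 1_{[y_{j-1},y_j)}|_*\le\eta$ for each $j$. Put
$$N_j(h)=\|\mathbf 1_{r\le y_j\lambda(t)}h\|_S,\qquad \|h\|_X=\max_{1\le j\le n}2^{-j}N_j(h).$$
The norm $X$ is equivalent to the norm $S$.

Assume $y_{n-1}\epsilon\le1$. If $r\le y_j\lambda(t)$ and $|x|+|\tau-t|\le r$ with $t,\tau\in I$, then $|x|\le y_j\lambda(\tau)$. Hence (2.6), (2.5), Lemma 1 and (2.1) give
$$N_j(\mathcal Th-\mathcal T\tilde h)\le C_0\eta\sum_{i\le j}N_i(h-\tilde h)+C_0(\|h\|_S+\|\tilde h\|_S)^4\|h-\tilde h\|_S,$$
where $C_0$ is absolute. Fix $\eta=1/(8C_0)$, which also fixes the partition. Then the first term is at most $\frac14\,2^j\|h-\tilde h\|_X$. So $\mathcal T$ is $\frac12$-Lipschitz on a ball of $X$ of small absolute radius. For small $\epsilon$ it maps this ball into itself, and it has a fixed point $h$.

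**Step 3: the solution.** We have $\Phi[h]\in\mathcal N$. Define
$$G(t,s)=g(s)+\int_s^t\Phi[h](\tau,s-\tau)\,d\tau.$$
By dominated convergence, $G\in C(I;L^2)$, and $G(t)$ has a limit $G_T$ in $L^2$ as $t\to T$. By (2.2), $G$ is the profile of a pair $(h,h_1)$ whose first component is our fixed point.

By (2.8) and (2.1), $\vec u=(W_\lambda+h,h_1)$ is a solution of (1.1) on $I$. Its trace is $W_\lambda(0)+G(t,t)=\lambda^{-1/2}+g$. It satisfies (1.3), where $u_L$ is the free wave with profile $G_T$. If $T<\infty$, then $\lambda\to0$, so $\vec u(t)$ has no limit in $\mathcal H$ and $T$ is the maximal time. This proves (b).

**Uniqueness.** Suppose that $u$ and $\tilde u$ have the same trace on a compact interval $[t_1,t_2]$. Let $e=u-\tilde u$ on $\{r\le\min(t-t_1,t_2-t)\}$, and $e=0$ elsewhere. Since $u,\tilde u\in S$, the function $V=u^4+\tilde u^4$ belongs to $L^2([t_1,t_2]\times\mathbb R^3)$.

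Suppose $e=0$ for $r<\rho_0$, where $\rho_0\ge0$. By (2.5)–(2.7), for $\rho>\rho_0$,
$$\|\mathbf 1_{r<\rho}e\|_{L^2L^\infty}\le C\|\mathbf 1_{\rho_0<r<\rho}V\|_{L^2L^2}\,\|\mathbf 1_{r<\rho}e\|_{L^2L^\infty}.$$
So $e=0$ for $r<\rho$ when $\rho$ is close to $\rho_0$. Hence $e=0$ everywhere, which proves (c). ∎

## 4. An a priori estimate

Fix $0\le\zeta\in C_c^\infty(1,2)$ with $\int\zeta=1$. For a large constant $R$, put $Z(y)=R^{-1}\zeta(y/R)$. We take $R$ large enough that $\psi\ge1$ on $[R,2R]$.

**Proposition 2.** *There are absolute constants $R,\delta_0,C$ with the following property. Let $u$ be a radial solution of $\Box u=u^5+F$ on $I=[t_1,t_2]$. Let $\lambda=a^2>0$ be $C^1$, and put $h=u-W_\lambda$ and $w=rh$. Assume*
$$\int Z(y)\,w(t,\lambda(t)y)\,dy=0\qquad(t\in I),\tag{4.1}$$
$$\sup_I\|(h,u_t)\|_{\mathcal H}+\|F\|_{L^1L^2}\le E,\qquad\sup_I\big(\|h\|_{L^6}+\|u_t\|_{L^2(r\le2R\lambda)}\big)\le\delta,$$
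*where $\delta(1+E)\le\delta_0$. Then*
$$\|a'\|_{L^2(I)}+\|h\|_{L^2(I;L^\infty)}\le CE.$$

*Proof.* Until $R$ is fixed, the constants $C$ and $C_0$ do not depend on $R$. The constant $\delta_0$ is chosen last.

Put $z=ru_t$, so that $w_t=z-a'\psi(r/\lambda)$. Differentiating (4.1) and integrating by parts gives
$$a'\Big(\int Z\psi\,dy+2\int(yZ)'\,y\,a\,h(t,\lambda y)\,dy\Big)=\int Z(y)z(t,\lambda y)\,dy.$$
The second integral is $O_R(\|h\|_{L^6})$. For small $\delta_0$ we obtain
$$|a'|\le2\int Z(y)|z(t,\lambda y)|\,dy,\qquad\text{and hence}\qquad|\lambda'|\le C_R\delta\le1/R.\tag{4.2}$$

Let $G$ be the profile of $(h,u_t)$, and put $\Phi=\Phi[h]+xF$. Since $I$ is compact, $\Phi\in\mathcal N$. Take a partition $0=y_0<\dots<y_{n-1}=R<y_n=\infty$. For $0\le j<n$ define
$$A_j(s)=\sup\{|G(t,s)|:\ t\in I,\ |s-t|>y_j\lambda(t)\},$$
with $\sup\emptyset=0$.

By (4.2), $y_j\lambda$ is $1$-Lipschitz. So the condition $s-t>y_j\lambda(t)$ persists as $t$ decreases, and the condition $t-s>y_j\lambda(t)$ persists as $t$ increases. Integrate (2.8) from $t_1$ in the first case and from $t_2$ in the second. This gives
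$$\|A_j\|_2\le CE+\|\mathbf 1_{|x|>y_j\lambda}\Phi\|_{\mathcal N}<\infty.\tag{4.3}$$

By (2.2), $|w_r|+|z|\le A_j(t+r)+A_j(t-r)$ for $r>y_j\lambda(t)$. By (4.1), $w(t,\cdot)$ has a zero in $[R\lambda,2R\lambda]$. Integrating from that zero, and using (4.2) for $a'$, we get
$$|w(t,r)|\le C(r+R\lambda)\,MA_j(t)\quad(r>y_j\lambda),\qquad|a'(t)|\le C\,MA_{n-1}(t)\le C\,MA_j(t).$$
Therefore, on $y_j<|x|/\lambda\le y_{j+1}$,
$$|\Phi|\le C\lambda^{-1}k_R(|x|/\lambda)\,MA_j(t)+C|x|(|h|^5+|F|),\qquad k_R=(y+R)W^4+|\psi'|.$$

Put $X=\|h\|_{L^2L^\infty}$ and $\eta=\max_j|k_R\mathbf 1_{(y_j,y_{j+1})}|_*$. Then (4.3), Lemma 1, (2.5) and (2.1) give
$$\|A_j\|_2\le C_0(E+\delta^3X^2)+C_0\eta\sum_{i\ge j}\|A_i\|_2.$$
We have $|k_R\mathbf 1_{(R,\infty)}|_*\le CR^{-4/3}$. So we can fix first $R$, and then the partition of $[0,R]$, so that $C_0\eta\le\frac12$. Descending induction on $j$ then bounds $\|A_0\|_2$ by an absolute multiple of $E+\delta^3X^2$.

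Since $\|h(t)\|_\infty+|a'(t)|\le C\,MA_0(t)$, we conclude that
$$X+\|a'\|_2\le C_1(E+\delta^3X^2).$$
This holds on every interval $[t_1,t]\subset I$. The corresponding $X$ is continuous in $t$ and vanishes at $t=t_1$. If $4C_1^2\delta^3E<1$, a continuity argument gives $X+\|a'\|_2\le2C_1E$. ∎

## 5. Proof of Theorem A(a)

Let $u$ satisfy (1.2) with $J\ge1$. By symmetry, take $\iota_1=1$.

**Step 1: preliminaries.** If $t_n\to T$ and $\rho_n=o(L(t_n))$, then
$$\|\nabla_{t,x}u_L(t_n)\|_{L^2(r\le\rho_n)}+\|u_L(t_n)\|_{L^6(r\le\rho_n)}\to0.\tag{5.1}$$
For $T<\infty$ this follows from the continuity of $\vec u_L$. For $T=\infty$ it follows from (2.2), by approximating the profile with compactly supported ones. In that case the same argument gives $\|u_L(t)\|_{L^6}\to0$.

We may assume that the $\lambda_j$ are continuous. Indeed, the equation
$$\|\nabla(u-u_L)(t)\|^2_{L^2(r\le\rho)}+\rho/L(t)=(j-1)\|\nabla W\|_2^2+\|\nabla W\|^2_{L^2(r\le1)}$$
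has a unique solution $\rho$. It is continuous in $t$, and (1.2) gives $\rho/\lambda_j\to1$.

Next consider the $C^1$ function
$$\Theta(t,\lambda)=\int yZ(y)\big(\lambda^{1/2}u(t,\lambda y)-W(y)\big)\,dy.$$
By (1.2) and (5.1), $\lambda_1^{1/2}u(t,\lambda_1\cdot)\to W$ in $H^1_{\rm loc}$. So $b\mapsto\Theta(t,b\lambda_1(t))$ converges in $C^1_{\rm loc}(0,\infty)$ to
$$b\mapsto\int Z(y)\big(b^{-1/2}q(by)-q(y)\big)\,dy.$$
This limit vanishes at $b=1$, with derivative $-\frac12\int Z\psi\ne0$. By the implicit function theorem there is a $C^1$ function $\lambda$, defined near $T$, with $\lambda/\lambda_1\to1$ and $\Theta(t,\lambda(t))=0$. The last identity is (4.1). We replace $\lambda_1$ by $\lambda$.

**Step 2: $J=1$.** Suppose $J\ge2$. Fix a small $\kappa>0$ and a sequence $t_n\to T$. Put $\rho_n=\kappa^2\lambda_2(t_n)$ and
$$u_n(t,r)=\rho_n^{1/2}u(t_n+\rho_nt,\rho_nr),\qquad0\le t\le1.$$
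Let $\lambda^{(n)}(t)$ and $\mu_n(t)$ be the corresponding rescalings of $\lambda$ and $\lambda_2$. Thus $\mu_n(0)=\mu:=\kappa^{-2}$.

By (1.2) and (5.1), $u_n(0)\to\iota_2W_\mu$ in $L^2_{\rm loc}$, and $\partial_tu_n(t)\to0$ in $L^2_{\rm loc}$ uniformly in $t$. Hence $u_n(t)\to\iota_2W_\mu$ in $L^2_{\rm loc}$ uniformly in $t$.

It follows that $\mu_n\to\mu$ uniformly. Otherwise, by continuity, there would be times $s_n$ with $\mu_n(s_n)\to\mu'\in(0,\infty)\setminus\{\mu\}$ along a subsequence. Then (1.2) would give $u_n(s_n)\to\iota_2W_{\mu'}$, a contradiction. Therefore, uniformly on $[0,1]$,
$$\lambda^{(n)}\to0,\qquad(u_n-W_{\lambda^{(n)}},\partial_tu_n)\to(\iota_2W_\mu,0)\quad\text{in }H^1\times L^2(r\le4).\tag{5.2}$$

Since $W_\mu=\kappa W(\kappa^2\cdot)$, we have $\|W_\mu\|_{H^1(r\le4)}\le C\kappa$. The function $v_n=\chi(r/2)u_n$ solves $\Box v_n=v_n^5+F_n$, with $F_n$ supported in $2\le r\le4$. For large $n$, (5.2) and the radial Sobolev inequality show that Proposition 2 applies to $v_n$ with $E,\delta\le C\kappa$. Drop the index $n$ and write $h=v_n-W_\lambda$. Then
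$$\|h\|_{L^\infty\dot H^1}+\|a'\|_{L^2}+\|h\|_{L^2L^\infty}\le C\kappa.\tag{5.3}$$

For $r\le2$, the functions $w=rh$ and $z=r\partial_tu_n$ satisfy
$$z_t=w_{rr}+5W_\lambda^4w+N,\qquad|N|\le Cr(W_\lambda^3h^2+|h|^5).$$
Test this equation against $\Psi\chi$, where $\Psi=\psi(r/\lambda)$ and $\chi=\chi(r)$. This is legitimate because $\Psi\chi/r$ is smooth on $\mathbb R^3$ and $C^1$ in $t$. Since $\Psi_{rr}+5W_\lambda^4\Psi=0$, we get
$$\Big[\int z\Psi\chi\,dr\Big]_{t=0}^{t=1}=\int_0^1\!\!\int\Big(w(\Psi\chi''+2\Psi_r\chi')+z\Psi_t\chi+N\Psi\chi\Big)dr\,dt.$$
Let $n\to\infty$, using (5.2) and (5.3).

- The left side tends to zero.
- The term $z\Psi_t\chi$ contributes $o(1)$, because $\|\Psi_t\|_{L^2(dr)}=C|a'|$.
- We have $\int rW_\lambda^3h^2\,dr\le C\lambda^{1/2}\|h\|_\infty^2$, which contributes $o(1)$.
- By the radial Sobolev and Hardy inequalities, $\int r|h|^5dr\le\|h\|_\infty\sup_r(rh^2)\int h^2dr\le C\kappa^4\|h\|_\infty$. This contributes $O(\kappa^5)$.
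- The term containing $w$ tends to $\sqrt3\,\iota_2\int rW_\mu\chi''dr=\sqrt3\,\iota_2\kappa+O(\kappa^5)$, because $\int r\chi''dr=1$.

Thus $\kappa\le C\kappa^5$ with $C$ absolute. This is false for small $\kappa$, so $J=1$.

**Step 3: admissibility.** Suppose $T=\infty$. Then $(u-W_\lambda,u_t)$ is bounded in $\mathcal H$, and Step 1 gives
$$\|u-W_\lambda\|_{L^6}+\|u_t\|_{L^2(r\le2R\lambda)}\to0.$$
For large $t_0$, apply Proposition 2 with $F=0$ on $[t_0,t]$, and let $t\to\infty$.

Suppose $T<\infty$. Fix $\rho>0$ so small that $\|\chi(\cdot/\rho)\vec u_L(T)\|_{\mathcal H}$ is much smaller than $\delta_0$, and put $v=\chi(r/\rho)u$. Then $\vec v-(W_\lambda,0)\to\chi(\cdot/\rho)\vec u_L(T)$ in $\mathcal H$. Also $F=\Box v-v^5$ is supported in $\rho\le r\le2\rho$ and is bounded in $L^2$. So for $t_0$ close to $T$, Proposition 2 applies to $v$ on every $[t_0,t]$, $t<T$, with uniform constants. On $r\ge\rho$, the function $u-W_\lambda$ is bounded by the radial Sobolev inequality.

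In both cases $a'\in L^2(t_0,T)$ and $u-W_\lambda\in L^2([t_0,T);L^\infty)$. The statement on the trace follows by letting $r\to0$. Theorem A is proved. ∎

## 6. Proof of Theorem B

Now $d\in\{4,5\}$, so $2<p\le3$. The notation of Sections 2–5 is no longer in force. We reverse time, so that blow-up occurs as $t\downarrow0$. Let $B_1$ be the unit ball, $\mathcal H_1=H^1\times L^2(B_1)$, and $\Omega=\{0<t\le1,\ 0\le r\le1\}$.

Call a function $v$ on $\Omega$ a *$J$-tower* if the following hold.

1. $v$ is continuous, is bounded on $\{t+r\ge s\}$ for each $s>0$, and solves (1.1) in distributions in $(0,1)\times B_1$.
2. $c(t):=v(t,0)$ is smooth and positive.
3. $\vec v\in C((0,1];\mathcal H_1)$, and $\vec v(t)-\sum_{j=1}^J(W_{\lambda_j(t)},0)$ converges in $\mathcal H_1$ as $t\to0$, for some continuous scales $\lambda_1\ll\dots\ll\lambda_J\ll t$.

The function $W$ is a $0$-tower. Given a $J$-tower $v$, we shall construct a $(J+1)$-tower.

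### 6.1. Solving outward from the axis

For $F$ on $\Omega$, extended by zero to other times, put
$$[F](t)=\int_0^1r|F(t,r)|\,dr+\sup_{0<r\le1}r^2|F(t,r)|.$$

**Lemma 3.** *There is a linear operator $\mathcal G$ with the following properties. If $\sup_t[F](t)<\infty$, then $e=\mathcal GF$ solves $\Box e=F$ in $\mathbb R\times B_1$, satisfies $\vec e\in C(\mathbb R;\mathcal H_1)$, and*
$$|e(t,r)|\le C\,\mathcal A|F|(t,r),\qquad\text{where}\quad\mathcal AF(t,r):=\frac1r\iint_{|t-\tau|+\rho<r}\rho F(\tau,\rho)\,d\rho\,d\tau.\tag{6.1}$$

*Proof.* Let $\sigma=(d-3)/2\in\{\frac12,1\}$, and let $P$ be the Legendre function $P_\sigma$. It satisfies
$$(z^2-1)P''+2zP'=\sigma(\sigma+1)P,\qquad P(1)=1,\qquad|P|+z|P'|\le Cz^\sigma\quad(z\ge1).$$
Define
$$\mathcal GF=-\iint_{|t-\tau|+\rho<r}KF\,d\rho\,d\tau,\qquad K=\frac12\Big(\frac\rho r\Big)^{\sigma+1}P(z),\qquad z=\frac{r^2+\rho^2-(t-\tau)^2}{2r\rho}.$$
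In terms of $\phi=r^{\sigma+1}e$, the equation $\Box e=F$ reads
$$\phi_{rr}-\phi_{tt}-\sigma(\sigma+1)r^{-2}\phi=-r^{\sigma+1}F.$$
We have $z_r^2-z_t^2=(z^2-1)/r^2$ and $z_{rr}-z_{tt}=2z/r^2$. So $P(z)$ solves the homogeneous equation, and it equals $1$ on the characteristics $|t-\tau|=r-\rho$. It is therefore the Riemann function, and $\Box\mathcal GF=F$ for $F\in C_c^\infty(\mathbb R\times(0,1))$.

On the domain of integration,
$$\max\Big(1,\frac{r^2-(t-\tau)^2}{2r\rho}\Big)\le z\le\frac r\rho,\qquad|z_t|,|z_r|\le\frac1\rho.$$
Hence $|K|\le C\rho/r$, which gives (6.1). Also $|\nabla_{t,r}K|\le C\rho r^{-1}(r^2-(t-\tau)^2)^{-1/2}$.

For $F\in C_c^\infty$, differentiate the integral and apply Hölder's inequality in $\tau$. This gives
$$|e|+|\nabla_{t,r}e|\le Cr^{-4/3}\|F\|_{L^3_tL^1(\rho d\rho)}+Cr^{-\sigma-1}\sum_\pm b_\pm(t\pm r),$$
where the boundary terms are $b_\pm(s)=\int_0^1\rho^{\sigma+1}|F(s\mp\rho,\rho)|\,d\rho$. Since $2\sigma+2=d-1$, it follows that
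$$\sup_t\|\vec e(t)\|_{\mathcal H_1}\le C\big(\|F\|_{L^3_tL^1(\rho d\rho)}+\|F\|_{L^2(\mathbb R\times B_1)}\big).$$
For $F$ as in the lemma, the right side is at most $C\sup_t[F]$. We conclude by density of $C_c^\infty$ for the norm on the right. ∎

### 6.2. Correctors

Let $\mathcal L=-\Delta-f'(W)$ and $\Lambda=D+y\partial_y$. Then $\mathcal L\Lambda W=0$. Moreover $\Lambda W=-D\omega y^{2-d}+O(y^{-d})$ at infinity, where $\omega=(d(d-2))^D$.

Let $A$ be the smooth radial solution of $\mathcal LA=\Lambda W$ with $A(0)=0$. Let $B=\frac14y^2\Lambda W$, which satisfies $\mathcal LB=-(\Lambda+1)\Lambda W$. We claim that for $y>0$ and $0\le j\le2$,
$$\big|(y\partial_y)^j(A-a_1\log y-a_0)\big|+\big|(y\partial_y)^j(B-b_0)\big|\le C/y,\tag{6.2}$$
where the constants satisfy
$$a_1=4,\ \ b_0=-2\quad(d=4),\qquad\qquad a_1=b_0=0,\ \ a_0>0\quad(d=5).$$

For $B$ this is explicit. For $A$, the radial ODE gives
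$$|A(y)|\le\int_0^ys\big(f'(W)|A|+|\Lambda W|\big)\,ds.$$
Since $f'(W)=O(y^{-4})$, Gronwall's lemma yields $|A|\le C\log(2+y)$. Hence $\Delta A=2a_1y^{-2}+O(y^{-3})$ at infinity. Integrating gives $A'=a_1/y+O(y^{-2})$, and (6.2) follows. For $d=5$, Green's identity for $A$ and $\Lambda W$ gives $2D^2\omega a_0=\int_0^\infty(\Lambda W)^2y^4dy>0$.

Write $\langle\cdot\rangle$ for the mean over $\theta\in\mathbb R/2\pi\mathbb Z$. For a constant $\ell_0>0$, put
$$\ell(\theta)=\ell_0(2+\sin\theta),\qquad\alpha=\ell^{1-D}\ell'',\qquad\beta=\ell^{-D}\ell'^2.$$
Integration by parts gives
$$\big\langle\alpha(a_0-a_1\log\ell)+b_0\beta\big\rangle=\begin{cases}2\langle\beta\rangle,&d=4,\\ \frac12a_0\langle\beta\rangle,&d=5.\end{cases}$$
This is the mean force mentioned in the introduction. It is positive and proportional to $\ell_0^{2-D}$, so we can fix $\ell_0$ to make it equal to $1$. Then the smooth periodic functions
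$$n_0=\alpha(a_0-a_1\log\ell)+b_0\beta-1,\qquad n_1=a_1\alpha$$
both have mean zero. Note that $n_1=0$ when $d=5$.

Let $\mathcal J(s)$ be the smooth radial solution of $\Delta\mathcal J+\mathcal J=0$ in $\mathbb R^d$ with $\mathcal J(0)=1$. For $d=4$ we also need
$$\mathcal Y(s)=\pi Y_1(s)/s+2/s^2+\gamma\mathcal J(s),$$
where $Y_1$ is the Bessel function of the second kind. By the series for $Y_1$, we can choose the constant $\gamma$ so that $\mathcal Y-\mathcal J\log s$ is an even entire function vanishing at $0$. We have
$$\Delta\mathcal Y+\mathcal Y=2/s^2=\Delta\log s.$$
For $s\ge1$, the functions $\mathcal J,\mathcal Y$ and all their derivatives are $O(s^{-3/2})$. For $d=5$, the terms containing $\mathcal Y$ below are absent.

### 6.3. The approximate solution

Let $\nu$ be a smooth function on $(0,1]$ with
$$0<\nu\le t/4,\qquad|\nu'|,|\nu''|\le1.$$
Such a $\nu$ can be taken below any prescribed positive continuous function: sum a locally finite partition of unity with sufficiently small coefficients.

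In this subsection, $\lesssim$ and $O(\cdot)$ allow a factor $C(t)$ that is locally bounded on $(0,1]$. This factor may depend on $v$, but **not on $\nu$**.

Treat $t,\theta,r$ as independent variables, and put
$$\mu=\nu^5,\qquad\varepsilon=(c\mu^2)^{1/(2-D)},\qquad\lambda=\varepsilon\ell(\theta),\qquad\xi=r/\mu,\qquad\mathbb L=|\log\nu|.$$
Thus $\lambda\lesssim\mu^2$. Define
$$h_{\rm in}=c\big(\alpha A(r/\lambda)+\beta B(r/\lambda)-1\big),\qquad h_\infty=c\big(n_0+n_1\log(r/\varepsilon)\big),$$
$$h_{\rm rad}=c\sum_{k\ne0}e^{ik\theta}\Big\{\Big(\hat n_0(k)+\hat n_1(k)\log\frac\mu{|k|\varepsilon}\Big)\mathcal J(|k|\xi)+\hat n_1(k)\mathcal Y(|k|\xi)\Big\},$$
$$h=h_{\rm in}-h_\infty+h_{\rm rad}.$$

By (6.2), $h_\infty$ is the leading part of $h_{\rm in}$ for $r\gg\lambda$. Since $n_0$ and $n_1$ have mean zero, replacing $\mathcal J$ by $1$ and $\mathcal Y$ by $\log$ in $h_{\rm rad}$ also gives exactly $h_\infty$. Consequently $h$ is $C^1$ up to the axis, where it equals $-c$. For fixed $\nu$, its second derivatives are at most logarithmically singular there.

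Let $\Box_0=\mu^{-2}\partial_\theta^2-\Delta$. By the choice of $\varepsilon$,
$$\mu^{-2}\partial_\theta^2W_\lambda=c\lambda^{-2}\big(-\alpha\Lambda W+\beta(\Lambda+1)\Lambda W\big)(r/\lambda)=\big(\Delta+f'(W_\lambda)\big)(c+h_{\rm in}).$$
The equations for $\mathcal J$ and $\mathcal Y$ give $\Box_0h_{\rm rad}=-\Delta h_\infty$. Therefore
$$\Box_0(W_\lambda+h)=f(W_\lambda)+f'(W_\lambda)(c+h_{\rm in})+\mu^{-2}\partial_\theta^2(h_{\rm in}-h_\infty).\tag{6.3}$$

We work in $r\le2\nu^4$, where $\xi\le2/\nu$. The Fourier coefficients decay rapidly, so (6.2) and the properties of $\mathcal J,\mathcal Y$ give
$$|h_{\rm rad}-h_\infty|\lesssim\mathbb L\min(\xi,1),\qquad|\partial_\theta^2(h_{\rm in}-h_\infty)|\lesssim\lambda/r,\qquad|h_r|\lesssim r^{-1}+\mathbb L\mu^{-1},\tag{6.4}$$
$$|\partial_t^i\partial_\theta^jh|\lesssim\mathbb L\nu^{-2i}\qquad(i+j\le2),\tag{6.5}$$
$$|h|+r|h_r|\lesssim\lambda/r+\mathbb L\xi^{-1/2}\lesssim\mathbb L\nu^{1/2}\qquad(\nu^4\le r\le2\nu^4).\tag{6.6}$$
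For (6.5), write $h=h_{\rm in}+(h_{\rm rad}-h_\infty)$. A $t$-derivative either falls on a coefficient, at cost $O(\nu^{-1})$, or produces $O(\nu^{-1})y\partial_y$ or $O(\nu^{-1})\xi\partial_\xi$. The operator $\xi\partial_\xi$ costs at most a further $O(\nu^{-1})$. For (6.6), write instead $h=(h_{\rm in}-h_\infty)+h_{\rm rad}$.

Put $\chi_\nu=\chi(r/\nu^4)$ and $Q=\chi_\nu(W_\lambda+h)$. Since $|\Lambda W|+|\Lambda^2W|\le CW$, (6.5) gives
$$|\partial_t^i\partial_\theta^jQ|\lesssim\nu^{-2i}(W_\lambda+\mathbb L)\mathbf 1_{r\le2\nu^4}\qquad(i+j\le2).\tag{6.7}$$
Now substitute $\theta=\theta(t)$, where $\theta'=1/\mu$, and define
$$U=v+Q,\qquad\mathcal R=f(U)-\Box U=f(U)-f(v)-\Box Q.$$

**Lemma 4.** *Given any positive continuous function on $(0,1]$, we can choose $\nu$ so that it bounds each of*
$$[\mathcal R],\qquad[\,|\chi_\nu h|^{p-1}],\qquad\lambda+|\lambda'|,\qquad\|\vec U-\vec v-(W_\lambda,0)\|_{\mathcal H_1}.$$

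*Proof.* Direct integration gives
$$[\mathbf 1_{r\le2\nu^4}]\lesssim\nu^8,\qquad[W_\lambda]\lesssim\lambda^{2-D}\mathbb L\lesssim\nu^{10}\mathbb L,\qquad[f'(W_\lambda)]\le C,\qquad[\xi f'(W_\lambda)]\lesssim\lambda/\mu\lesssim\nu^5.$$
By (6.3), $\mathcal R$ is, up to signs, the sum of four terms.

*(i) The slow derivatives* $2\mu^{-1}Q_{t\theta}+Q_{tt}+\theta''Q_\theta$. By (6.7), these are $O\big(\nu^{-7}(W_\lambda+\mathbb L)\mathbf 1_{r\le2\nu^4}\big)$. They contribute $O(\nu\mathbb L)$ to $[\mathcal R]$.

*(ii) The commutator* of $\Delta$ and $\chi_\nu$, applied to $W_\lambda+h$. On its support, $W_\lambda+r|\partial_rW_\lambda|\lesssim(\lambda/r^2)^D\lesssim\nu^2$. By (6.6), this term contributes $O(\nu^{1/2}\mathbb L)$.

*(iii) The matching error* $\chi_\nu\mu^{-2}\partial_\theta^2(h_{\rm in}-h_\infty)$. By (6.4) it is $O(r^{-1}\mathbf 1_{r\le2\nu^4})$, so it contributes $O(\nu^4)$.

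*(iv) The nonlinear error*
$$f(U)-f(v)-\chi_\nu f(W_\lambda)-\chi_\nu f'(W_\lambda)(c+h_{\rm in}).$$
It vanishes for $r\ge2\nu^4$, and it is $O(\mathbb L^3)$ for $\nu^4\le r\le2\nu^4$. For $r\le\nu^4$, use
$$|f(X+Y)-f(X)-f'(X)Y|\le C(|X|^{p-2}Y^2+|Y|^p)$$
with $X=W_\lambda$ and $Y=v+h=O(\mathbb L)$. The error then equals
$$f'(W_\lambda)(v-c+h_{\rm rad}-h_\infty)+O\big(\mathbb L^3(1+W_\lambda)\big).$$
By (6.4), term (iv) contributes $O\big(\nu+\sup_{r\le\nu^4}|v(t,r)-c(t)|\big)$.

Altogether,
$$[\mathcal R]\lesssim\nu^{1/3}+\sup_{r\le\nu^4}|v(t,r)-c(t)|.$$
Next, $[\,|\chi_\nu h|^{p-1}]\lesssim\nu^8\mathbb L^2$ and $\lambda+|\lambda'|\lesssim\mu$. Finally, (6.4), (6.5) and (6.7) give
$$\|\chi_\nu h\|_{H^1}\lesssim\nu^3\mathbb L,\qquad\Big\|\frac{dQ}{dt}\Big\|_{L^2}\lesssim\mu^{-1}(\lambda+\nu^8)\mathbb L\lesssim\nu^3\mathbb L,$$
while $\|(1-\chi_\nu)W_\lambda\|_{H^1(B_1)}\lesssim(\lambda/\nu^4)^D\lesssim\nu$.

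The implicit factors are locally bounded and independent of $\nu$, and $v$ is locally uniformly continuous. So all these bounds fall below the prescribed function once $\nu$ is below a suitable positive continuous function. ∎

### 6.4. The exact solution

We look for $u=U+e$, where
$$e=\mathcal G\big(\mathcal R+f(U+e)-f(U)\big)\qquad\text{on }\Omega.\tag{6.8}$$
By property 1 of $v$, there is a continuous decreasing function $\Gamma\ge1$ on $(0,2]$ with $(1+|v(t,r)|)^{p-1}\le\Gamma(t+r)$. For $|e|,|\tilde e|\le1$ we have
$$|f(U+e)-f(U+\tilde e)|\le CV|e-\tilde e|,\qquad V=W_\lambda^{p-1}+|\chi_\nu h|^{p-1}+\Gamma(t+r),\tag{6.9}$$
where $C$ depends only on $d$.

Let $\eta>0$ be a small constant depending only on $d$. Choose $0=y_0<\dots<y_n=\infty$ with $\int_{y_{j-1}}^{y_j}yW^{p-1}dy\le\eta$ for each $j$, and put
$$\vartheta(s)=\frac1{\Gamma(s)}\exp\Big(-\frac1\eta\int_s^2\Gamma\Big).$$
Then $\vartheta$ is increasing, $\Gamma\vartheta\le1$, and $\int_0^s\Gamma\vartheta\le\eta\vartheta(s)$.

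None of these choices depends on $\nu$. By Lemma 4, we can therefore choose $\nu$ so that
$$[\mathcal R](t)\le\eta2^{-n}\vartheta(t),\qquad[\,|\chi_\nu h|^{p-1}]\le\eta,\qquad y_{n-1}|\lambda'|\le1,$$
$$\lambda\le t\lambda_1,\qquad\|\vec U-\vec v-(W_\lambda,0)\|_{\mathcal H_1}\le t.\tag{6.10}$$
Here we set $\lambda_1=t$ if $J=0$.

Define a weight $\varpi\le1$ by
$$\varpi(t,r)=2^{j-n}\vartheta(t+r)\qquad\text{when }y_{j-1}\le r/\lambda(t)<y_j.$$
Let $(t,r)$ be such a point, and let $(\tau,\rho)\in\Omega$ satisfy $|t-\tau|+\rho<r$. Then $\tau+\rho<t+r$. Also $\rho<y_j\lambda(\tau)$, by the bound on $\lambda'$. Hence, at $(t,r)$,
$$\mathcal A(W_\lambda^{p-1}\varpi)\le2\eta\sum_{i\le j}2^{i-n}\vartheta(t+r)\le4\eta\varpi,\qquad\mathcal A(|\chi_\nu h|^{p-1}\varpi)\le2\eta\varpi,$$
$$\mathcal A(\Gamma\varpi)\le2^{j-n}\int_0^{t+r}\Gamma\vartheta\le\eta\varpi,\qquad\mathcal A|\mathcal R|\le2\eta\varpi.$$
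By (6.1) and (6.9), for small $\eta$ the right side of (6.8) is a contraction of the set $\{|e|\le\varpi\}$ in the norm $\sup|e|/\varpi$. On this set, the source $F=\mathcal R+f(U+e)-f(U)$ satisfies $\sup_t[F]<\infty$, because $\Gamma\vartheta\le1$. So Lemma 3 applies.

Let $e$ be the fixed point. Then $u=U+e$ solves (1.1) in $(0,1)\times B_1$, and $\vec e\in C([0,1];\mathcal H_1)$. In particular, $e$ is continuous for $r>0$. Near any point of the axis with $t>0$ we have $|F|\le C/r$, so (6.1) gives $|e|\le Cr$ there. Thus $u$ is continuous on $\Omega$, and
$$u(t,0)=c+(\lambda^{-D}-c)=\lambda(t)^{-D}$$
is smooth and positive.

Since $|e|\le1$ and $Q$ is supported in $r\le t$, the function $u$ is bounded on each set $\{t+r\ge s\}$. Finally, (6.10) and the continuity of $\vec e$ at $t=0$ give property 3, with $\lambda$ as the new innermost scale. So $u$ is a $(J+1)$-tower. By induction, $J$-towers exist for every $J$.

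### 6.5. Extension to $\mathbb R^d$

Let $v$ be a $J$-tower with $J\ge1$. Extend the limit in property 3 to a pair $\vec u_*\in\mathcal H$. Let $u^*$ be the local solution of (1.1) with $\vec u^*(0)=\vec u_*$.

On the annulus $\frac14<r<\frac34$, both $v$ and $u^*$ are bounded finite-energy solutions, and they have the same data at $t=0$. By the local energy inequality for their difference, they agree on $\frac14+t<r<\frac34-t$ for small $t$.

Define $u=v$ for $r\le\frac12$ and $u=u^*$ for $r\ge\frac12$. For small $t_0$, this function solves (1.1) in distributions, and $\vec u\in C((0,t_0];\mathcal H)$. It belongs to $L^p_{\rm loc}L^{2p}$, since $v$ is bounded on compact time intervals. So it is a solution in our sense. Moreover,
$$\vec u(t)-\sum_{j=1}^J(W_{\lambda_j(t)},0)\to\vec u_*\quad\text{in }\mathcal H\quad\text{as }t\downarrow0.$$
In particular, $u$ cannot be continued to $t=0$. Take $u_L$ to be the free wave with data $\vec u_*$ and reverse time. This proves Theorem B. ∎

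## References

[1] X. Chen, J. Holmer, S. Shen, *Conformal oscillation, a global Kelvin tower, and concentric Type II blow-up for the three-dimensional quintic wave equation*, arXiv:2611.41699.

[2] R. Donninger, M. Huang, J. Krieger, W. Schlag, *Exotic blowup solutions for the $u^5$ focusing wave equation in $\mathbb R^3$*, Michigan Math. J. 63 (2014).

[3] R. Donninger, J. Krieger, *Nonscattering solutions and blowup at infinity for the critical wave equation*, Math. Ann. 357 (2013).

[4] T. Duyckaerts, C. Kenig, F. Merle, *Classification of radial solutions of the focusing, energy-critical wave equation*, Camb. J. Math. 1 (2013).

[5] J. Gu, J. Jendrej, L. Zhao, *Construction of multi-bubble solutions for the energy-critical wave equation in dimension four*, arXiv:2606.04449.

[6] S. Hwang, K. Kim, *Construction of infinite time bubble tower solutions to critical wave maps equation*, arXiv:2603.01793.

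[7] J. Jendrej, *Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5*, J. Funct. Anal. 272 (2017).

[8] J. Jendrej, *Construction of two-bubble solutions for energy-critical wave equations*, Amer. J. Math. 141 (2019).

[9] J. Jendrej, J. Krieger, *Concentric bubbles concentrating in finite time for the energy critical wave maps equation*, preprint (2025).

[10] J. Jendrej, Y. Martel, *Construction of multi-bubble solutions for the energy-critical wave equation in dimension 5*, J. Math. Pures Appl. 139 (2020).

[11] T. Kim, *No bubble trees for the 1-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions*, arXiv:2608.22447.

[12] S. Klainerman, M. Machedon, *Space-time estimates for null forms and the local existence theorem*, Comm. Pure Appl. Math. 46 (1993).

[13] J. Krieger, J. M. Palacios, *Long finite time bubble trees for two co-rotational wave maps*, arXiv:2602.22825.

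[14] J. Krieger, W. Schlag, *Full range of blow up exponents for the quintic wave equation in three dimensions*, J. Math. Pures Appl. 101 (2014).

[15] J. Krieger, W. Schlag, D. Tataru, *Slow blow-up solutions for the $H^1(\mathbb R^3)$ critical focusing semilinear wave equation*, Duke Math. J. 147 (2009).

[16] M. Pillai, *Global, non-scattering solutions to the quintic, focusing semilinear wave equation on $\mathbb R^{1+3}$*, arXiv:2108.12024.

[17] R. Shen, *Nonexistence of multi-bubble radial solutions to the 3D energy critical wave equation*, arXiv:2603.21602.
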